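\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\N}{\mathbf N}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\XX}{\mathbf X}
\newcommand{\YY}{\mathbf Y}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Explosion and non-explosion for the\\ generalised parabolic Anderson model}
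\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the lifetime of solutions to the generalised parabolic Anderson model on the two-dimensional torus, driven by spatial white noise, when the coefficients are unbounded. We first prove global existence under an Osgood-type condition. It allows for the quadratic gradient term, and it covers every Lipschitz noise coefficient $g$ whose second and third derivatives grow polynomially. We then show that, in the absence of the gradient term, rapid growth of $g$ also prevents explosion, through the effect of the renormalisation. In particular, solutions are global for every polynomial $g$.

Explosion does occur between these two regimes. For $g(u)=u(\log|u|)^a$, all solutions are global if $a\le\frac12$ or $a>a_\star$, while large solutions explode if $\frac12<a<a_\star$. Here $a_\star\approx1.074$ is $2\pi$ times the optimal constant in Ladyzhenskaya's inequality.
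\end{abstract}

\tableofcontents

\section{Introduction}

This article addresses the question of when solutions to
\begin{equation}\label{e:PAMg}
\partial_tu=\Delta u+f_{ij}(u)\,\partial_iu\,\partial_ju+g(u)\,\xi\;,\qquad u(0)=u_0\;,
\tag{PAMg}
\end{equation}
exist for all times. Here $\xi$ is white noise on $\T^2=\R^2/\mathbf Z^2$, constant in time, $g$ is a smooth function, and $f$ is a smooth function with values in the symmetric matrices. The products in \eqref{e:PAMg} have no classical meaning, and this is one of the two equations for which Hairer \cite{Hai14} constructed local solutions when introducing regularity structures.

Let us recall his result. Fix a smooth radial mollifier $\rho$ supported in the unit ball and a constant $c_0\in\R$. Set $\xi_\eps=\rho_\eps*\xi$ and $C_\eps=\frac1{2\pi}\log\frac1\eps+c_0$, and let $u_\eps$ be the classical solution to
\begin{equation}\label{e:ren}
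\partial_tu_\eps=\Delta u_\eps+f_{ij}(u_\eps)\bigl(\partial_iu_\eps\partial_ju_\eps-\tfrac12\delta_{ij}C_\eps g^2(u_\eps)\bigr)+g(u_\eps)\bigl(\xi_\eps-C_\eps g'(u_\eps)\bigr)
\end{equation}
with initial condition $u_0$. Throughout, $\eps$ runs over the negative powers of $2$, and $\alpha\in(\frac12,\frac9{10})$ is fixed. The following is \cite[Thm~1.11]{Hai14}, in the pathwise form provided by \cite[Cor.~9.3, Prop.~9.4, Thm~10.19]{Hai14} and the Borel--Cantelli lemma.

\begin{theorem}[Hairer]\label{thm:local}
Almost surely, the following holds for all $f$, $g$ and $u_0\in\CC^\alpha(\T^2)$. There exist $T_\infty\in(0,\infty]$ and a continuous function $u$ on $[0,T_\infty)\times\T^2$ such that $u_\eps\to u$ uniformly on $[0,T]\times\T^2$ for every $T<T_\infty$. If $T_\infty<\infty$, then $\|u(t)\|_\alpha\to\infty$ as $t\uparrow T_\infty$.
\end{theorem}

\begin{remark}
Our $C_\eps$ plays the role of $2C_\eps$ in \cite[Thm~1.11]{Hai14}. The prefactor $\frac1{2\pi}$ matters below. It is forced by the variance of $\nabla\Delta^{-1}\xi_\eps$, which is computed in \cite{HL15}; the prefactor displayed in \cite{Hai14} appears to be a misprint.
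\end{remark}

Theorem~\ref{thm:local} makes no growth assumption and gives no information on whether $T_\infty$ is finite. Apart from the linear case and the case where $g$ has zeros that confine the solution, the global results known to us require bounded coefficients, see Section~\ref{sec:related}. Our aim is to find out what happens without this restriction.

\subsection{Main results}

Write $D=g\,\partial_u$ and $F=g'I+gf$, where $I$ is the identity matrix. Our first result deals with coefficients of moderate growth.

\begin{theorem}[Slow growth]\label{thm:slow}
Assume that there are non-decreasing functions $\beta,N\colon\R_+\to[2,\infty)$ such that
\[
|g'|+|g|\,|f|\le\beta(|u|)\;,\qquad \beta(|u|)+|DF|+|D^2F|\le N(|u|)\;,
\]
and such that
\begin{equation}\label{e:Osgood}
\int_1^\infty\frac{du}{u\,\beta(u)^2\log N(u)}=\infty\;.
\end{equation}
Then, almost surely, $T_\infty=\infty$ for every $u_0$.
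\end{theorem}

One might expect explosion as soon as $g$ grows much faster than \eqref{e:Osgood} allows. This turns out to be false.

\begin{theorem}[Fast growth]\label{thm:fast}
Let $f=0$. Assume that $|g'(u)|\to\infty$ as $|u|\to\infty$ and that, for some $c,C>0$ and all large $|u|$,
\begin{equation}\label{e:fast}
c\,(g')^2\le g\,g''\le C\,(g')^2\;,\qquad |g^2g'''|\le C|g'|^3\;.
\end{equation}
Then, almost surely, for every $u_0$ one has $T_\infty=\infty$ and $\sup_{t\ge0}\|u(t)\|_{L^\infty}<\infty$.
\end{theorem}

These two theorems are proved in Sections~\ref{sec:slow} and~\ref{sec:fast} respectively.

\begin{corollary}
Almost surely, all solutions to \eqref{e:PAMg} are global in each of the following cases.
\begin{enumerate}
\item $f=0$ and $g$ is any polynomial.
\item $f=0$, $g$ is globally Lipschitz, and $g''$, $g'''$ have at most polynomial growth.
\item $f$, $g$ and their first three derivatives are bounded.
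\end{enumerate}
\end{corollary}

\begin{proof}
Polynomials of degree at least $2$ satisfy \eqref{e:fast}. In all the other cases, Theorem~\ref{thm:slow} applies with $\beta$ constant and $N$ a polynomial.
\end{proof}

This suggests that solutions might be global for \emph{every} smooth $g$. We show that they are not, and we locate the region of explosion. Let $\chi$ be the optimal constant in Ladyzhenskaya's inequality
\begin{equation}\label{e:GN}
\|\phi\|_{L^4}^4\le\chi\,\|\nabla\phi\|_{L^2}^2\|\phi\|_{L^2}^2\;,\qquad\phi\in H^1(\R^2)\;,
\end{equation}
and set $a_\star=2\pi\chi$. A Gaussian gives the ratio $\frac1{2\pi}$ in \eqref{e:GN}. It does not solve the Euler--Lagrange equation $-\Delta\phi+\lambda\phi=\mu\phi^3$, so that $a_\star>1$. Numerically, $a_\star\approx1.074$, see \cite{Wei83}.

\begin{theorem}[The window of explosion]\label{thm:log}
Let $f=0$ and let $g(u)=u(\log|u|)^a$ for large $|u|$. The following holds almost surely.
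\begin{enumerate}
\item If $a\le\frac12$, then $T_\infty=\infty$ for every $u_0$.
\item If $\frac12<a<a_\star$, then for every $t>0$ there exists a (random) $M$ such that $\inf u_0\ge M$ implies $T_\infty\le t$.
\item If $a>a_\star$, then $T_\infty=\infty$ and $\sup_{t\ge0}\|u(t)\|_{L^\infty}<\infty$ for every $u_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $a\le\frac12$, both $DF$ and $D^2F$ are bounded. We can therefore take for $\beta$ and $N$ multiples of $\sqrt{\log(e+u)}$ in Theorem~\ref{thm:slow}. The second claim is proved in Section~\ref{sec:explosion} and the third in Section~\ref{sec:fast}.
\end{proof}

\begin{remark}
The case $a=a_\star$ is not decided here. It seems to require the logarithmic corrections to the large deviation bounds of Section~\ref{sec:noise}. Note also that our arguments are specific to white noise in dimension two.
\end{remark}

\subsection{General methodology}

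We first explain heuristically where the two thresholds come from. Let $f=0$. Where $g>0$, the function $v=\int^u du/g$ solves
\[
\partial_tv=\Delta v+g'\,\bigl(|\nabla v|^2-C_\eps\bigr)+\xi_\eps\;.
\]
If $g'$ were equal to a large constant $\beta$, then $e^{\beta v}$ would solve the linear equation with potential $\beta\xi_\eps-\beta^2C_\eps$, whose natural length scale is roughly $1/\beta$. The part of the counterterm coming from larger scales has nothing to cancel, and it acts as a damping of rate $\frac1{2\pi}\beta^2\log\beta$. On the other hand, the most favourable fluctuation of the noise in a region of diameter $\beta^{\sigma-1}$ produces growth at rate $\sigma\chi\beta^2\log\beta$.

Such a fluctuation only helps while $\beta$ stays of the same order. After that, the solution has to find another one at a smaller scale. For $g=u(\log u)^a$, the value of $\beta$ doubles when $\log u$ increases by about $\beta^{1/a}$. This lets the solution reach distances of order $\beta^{\sigma-1}$ with $\sigma=1\wedge\frac1a$. Growth thus wins if $\sigma\chi>\frac1{2\pi}$, that is if $a<a_\star$. In that case each doubling takes a time of about $\beta^{1/a-2}$, and these times are summable if $a>\frac12$.

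The proofs use the comparison principle for \eqref{e:ren}. In Section~\ref{sec:barriers} we show how to transfer barriers from one noise to another, uniformly in $\eps$. In Section~\ref{sec:noise} we show that, at small scales, the suitably normalised noise is everywhere close to an $L^2$ function, and we estimate how often this function has a large norm. Upper bounds are then obtained by following a path of high values of $u$ backwards in time. Lower bounds are obtained by moving a conical barrier from one favourable spot to the next.

\subsection{Related results}\label{sec:related}

For $f=0$, local solutions were also constructed in \cite{GIP15}. It was observed in \cite{CFG17} that zeros of $g$ provide barriers. Global existence for general bounded $g$ and $f=0$ is due to Chandra, de Lima Feltes and Weber \cite{CFW24}; see also Shen, Zhu and Zhu \cite{SZZ24,SZZ26}, the second of which treats the whole plane. Esquivel and Schwarzfischer \cite{ES26} extended this to the full subcritical regime by comparing with solutions started from constants, and the iteration in Section~\ref{sec:slow} follows their scheme. Sauer and Steele \cite{SS26} treated the generalised KPZ equation with bounded coefficients in one space dimension. Our Proposition~\ref{prop:cont} is a counterpart to their continuation criterion, with a different proof. These works cover noises rougher than ours, but they assume bounded coefficients. For noise that is white in time, explosion has long been studied by martingale methods, see for example \cite{Mue00,CFHS23}.

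The constant $\chi$ was identified by Chouk and van Zuijlen \cite{CvZ21} as governing the top eigenvalue of the Anderson Hamiltonian on large boxes. Subtracting the solution to the linear equation, so that only Young products remain, is as in \cite{HL15}. Combining Borell's inequality with Cameron--Martin shifts of an enhanced noise is familiar from rough paths \cite{FO10}; see also \cite{HW15} for large deviations of models. The path argument in Section~\ref{sec:fast} is modelled on the duality argument for Lipschitz percolation in \cite{DDGHS10}.

\subsection{Notations}

We write $B_R$ for the centred ball in $\R^2$, $\CC^\gamma=B^\gamma_{\infty,\infty}$ for non-integer $\gamma$, and $\|\cdot\|$ for the $L^2$ norm. We denote by $\|\phi\|_{\gamma;R}$ the infimum of the $\CC^\gamma(\R^2)$ norms of all distributions agreeing with $\phi$ on $B_{R+1}$. For $R=\infty$, this is the global norm. For matrices, $|M|$ is the operator norm and $M:M'=M_{ij}M'_{ij}$. We use the standard product, embedding and Schauder estimates in Besov spaces \cite{BCD11} without further comment.

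Equation \eqref{e:ren} is invariant under $(g,\xi)\mapsto(-g,-\xi)$, and $-u_\eps$ solves it with coefficients $-f(-\cdot)$ and $-g(-\cdot)$. All our assumptions are preserved by these maps. To exclude explosion, it therefore suffices to prove upper bounds on $u$, and we may assume $g>0$ on any interval where $g$ does not vanish.

\section{Drivers and barriers}\label{sec:barriers}

In this section, we rewrite the equation in a form which only involves Young products, and we show that barriers are stable under perturbations of the noise.

\subsection{Drivers}

Fix a radial kernel $K$ supported in $B_{1/4}$, smooth away from the origin and equal to $-\frac1{2\pi}\log|y|$ near it. Then $-\Delta K=\delta_0-S$ with $S$ smooth.

\begin{definition}
A \emph{driver} is a triple $\XX=(X,Z,\zeta)$ with $Z$ matrix-valued. We set
\[
\tn{\XX}_R=\|X\|_{0.9;R}+\|Z\|_{-0.3;R}+\|\zeta\|_{0.9;R}\;,\qquad
[\XX]_R=\|X\|^2_{0.9;R}+\|Z\|_{-0.3;R}+\|\zeta\|^2_{0.9;R}\;,
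\]
and $b\cdot\XX=(bX,b^2Z,b\zeta)$. The driver associated to $p\in L^2_{\rm loc}$ and $c\in\R$ is
\[
\XX[p,c]=\bigl(K*p,\ \nabla K*p\otimes\nabla K*p-\tfrac c2I,\ S*p\bigr)\;.
\]
\end{definition}

For real $n\ge1$ and $x\in\T^2$, let $\eta=n^{-1}\xi(x+\cdot/n)$, which is a white noise with period $n$. Set $\eta_\delta=\rho_\delta*\eta$ and $\YY^{n,x}_\delta=\XX[\eta_\delta,C_\delta]$.

\begin{lemma}\label{lem:tails}
There exist $\kappa>0$ and random drivers $\YY^{n,x}$ such that, for every $R<\infty$, there are $c,C>0$ with
\[
\PP\bigl([\YY^{n,x}_\delta]_R>\lambda\bigr)+\PP\bigl(\tn{\YY^{n,x}_\delta-\YY^{n,x}}_R>\delta^\kappa\lambda\bigr)\le Ce^{-c\lambda}\;,
\]
uniformly over $n\ge1$, $x\in\T^2$, $\delta\le\frac18$ and $\lambda>0$.
\end{lemma}

\begin{proof}
On balls of radius $\frac12$, $\eta$ has the law of planar white noise, so it suffices to consider the latter. By radial symmetry, the covariance matrix of $\nabla K*\eta_\delta(0)$ is $\frac12(C_\delta+\mathrm{const}+O(\delta))I$. Convergence of the three components in $L^2(\PP)$, at an algebraic rate, is shown in \cite[Secs~2--3]{HL15} and, for the individual entries of $Z$, in the proof of \cite[Thm~10.19]{Hai14}. The tail bounds follow because $X$ and $\zeta$ are Gaussian and $Z$ belongs to a Banach space valued chaos of order two \cite[Sec.~3.2]{LT91}.
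\end{proof}

In particular, $\YY^{n,x}_{n\eps}\to\YY^{n,x}$ almost surely for any fixed $(n,x)$. We take this as the definition of $\YY^{n,x}$, viewed as a function of $\xi$, whenever the limit exists.

\subsection{Barriers}

Let $g>0$ on some interval containing a point $u^0$, and let $v$ be the primitive of $1/g$ there with $v(u^0)=0$. Given $(t,x)$, a scale $n$ and $\beta>0$, set
\begin{equation}\label{e:chart}
V(s,y)=\beta\,v\bigl(u_\eps(t+s/n^2,x+y/n)\bigr)\;.
\end{equation}
A direct calculation shows that \eqref{e:ren} is equivalent to
\begin{equation}\label{e:V}
\CE(V):=\partial_sV-\Delta V-\Phi(V):\bigl(\nabla V\otimes\nabla V-\tfrac c2I\bigr)-p=0\;,
\end{equation}
with
\begin{equation}\label{e:data}
p=\frac\beta n\,\eta_{n\eps}\;,\qquad c=\frac{\beta^2}{n^2}\,C_\eps\;,\qquad\Phi^{(j)}(\beta v(u))=\frac{D^jF(u)}{\beta^{j+1}}\quad(j=0,1,2)\;.
\end{equation}
Likewise, a function $\bar V$ with $\CE(\bar V)>0$ and values in the range of $\beta v$ corresponds to a strict classical supersolution $\bar u$ to \eqref{e:ren}. If $u_\eps<\bar u$ on the parabolic boundary of a cylinder, then the same holds inside, as one sees by looking at a first point of contact. The same goes for subsolutions.

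The following lemma is our main analytical tool. In its statement, $\CE$ and $\bar\CE$ are defined by \eqref{e:V} from $(p,c,\Phi)$ and $(\bar p,\bar c,\bar\Phi)$ respectively.

\begin{lemma}\label{lem:stab}
There exists $P>0$ such that the following holds for all $R\in[1,\infty]$, $T>0$, $A\ge2$ and $\iota\in(0,1]$. Let $p,\bar p$ be smooth, let $\XX=\XX[p,c]$ and $\bar\XX=\XX[\bar p,\bar c]$, and let $V$ be smooth on $[0,T]\times\R^2$. Assume that
\[
\tn{\XX}_R\;,\quad\tn{\bar\XX}_R\;,\quad\|\Phi\|_{C^2}\;,\quad\|\bar\Phi\|_{C^2}\;,\quad\sup_{s\le T}\|V(s)-X\|_{3/2;R}
\]
are all bounded by $A$, and that $d:=\tn{\XX-\bar\XX}_R+\|\Phi-\bar\Phi\|_{C^1}\le\iota A^{-P}$. Then there is a continuous function $\bar V$, of class $C^{1,2}$ for $s>0$, such that
\[
|\bar V-V|\le\iota\;,\qquad|\bar\CE(\bar V)-\CE(V)|\le\iota\qquad\text{on }(0,T]\times B_R\;.
\]
For $R=\infty$ we assume that the data are periodic in space, and then so is $\bar V$.
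\end{lemma}

\begin{proof}
Set $W=V-X$. Since $-\Delta X=p-\zeta$, we have $\CE(V)=(\partial_s-\Delta)W-\CN(W)$, where
\[
\CN(W)=\Phi(X+W):\bigl(Z+\nabla X\otimes\nabla W+\nabla W\otimes\nabla X+\nabla W\otimes\nabla W\bigr)+\zeta\;.
\]
Define $\bar\CN$ similarly. Let $\omega$ be a cutoff function equal to $1$ on $B_R$ and supported in $B_{R+1}$, with derivatives bounded independently of $R$. The products $\CC^{-0.1}\times\CC^{1/2}\to\CC^{-0.1}$ and $\CC^{0.9}\times\CC^{-0.3}\to\CC^{-0.3}$ are continuous. Hence there is a universal $P_0$ such that, for $z,z'$ in the unit ball of $\CC^{3/2}$,
\begin{align*}
\|\omega(\bar\CN(W+z)-\bar\CN(W+z'))\|_{-0.3}&\le A^{P_0}\|z-z'\|_{3/2}\;,\\
\|\omega(\bar\CN(W)-\CN(W))\|_{-0.3}&\le A^{P_0}d\;.
\end{align*}
Consider the equation
\[
(\partial_s-\Delta+\mu)z=\omega\bigl(\bar\CN(W+z)-\CN(W)\bigr)\;,\qquad z(0)=0\;.
\]
For $\mu\ge1$, the inverse of $\partial_s-\Delta+\mu$ maps $L^\infty_s\CC^{-0.3}$ into $C_s\CC^{3/2}$ with norm at most $C\mu^{-1/10}$, uniformly in $T$. For $\mu=(2CA^{P_0})^{10}$, the contraction principle thus gives a solution with $\sup_s\|z(s)\|_{3/2}\le d$. Since $p$ and $\bar p$ are smooth, the right hand side is continuous in time and H\"older continuous in space, so that $z$ is a classical solution. The function $\bar V=\bar X+W+z$ satisfies $\bar\CE(\bar V)=\CE(V)-\mu z$ and $|\bar V-V|\lesssim d$ on $B_R$. The claim follows by taking $P$ large.
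\end{proof}

\section{Slowly growing coefficients}\label{sec:slow}

We first show that only the supremum norm needs to be controlled, and then prove Theorem~\ref{thm:slow}.

\subsection{A continuation criterion}

The gradient term in \eqref{e:PAMg} is critical for the supremum norm, so the following statement requires an argument. We use the Doss--Sussmann transformation and a classical rescaling technique.

\begin{proposition}\label{prop:cont}
Almost surely, for all smooth $f,g$ and every $u_0$, if $T_\infty<\infty$ then $u$ is unbounded on $[0,T_\infty)\times\T^2$.
\end{proposition}

\begin{proof}
Suppose that $T_\infty<\infty$ and that $u$ is bounded. By Theorem~\ref{thm:local}, there are $t_j\uparrow T_\infty$ and $\eps_j\to0$ such that the functions $u_{\eps_j}$ are uniformly bounded on $[0,t_j]$, while $\|u_{\eps_j}(t_j)\|_\alpha\to\infty$. We can therefore assume that $g$ has compact support. Let $\Theta$ be its flow, so that $\partial_X\Theta(X,w)=g(\Theta(X,w))$ and $\Theta(0,w)=w$.

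Let $(X,Z,\zeta)=\XX[\xi_{\eps_j},C_{\eps_j}]$. By Lemma~\ref{lem:tails}, these drivers are bounded in $\tn{\cdot}_\infty$. Define $w_j$ by $u_{\eps_j}=\Theta(X,w_j)$. The $w_j$ are uniformly bounded and, by the chain rule, they solve
\begin{equation}\label{e:DS}
\partial_tw=\Delta w+a_1:Z+a_2:(\nabla X\otimes\nabla w)+a_3:(\nabla w\otimes\nabla w)+a_4\zeta\;,
\end{equation}
where the $a_i$ are fixed smooth functions of $(X,w)$. Write $[w]$ for the $\frac12$-H\"older seminorm of $\nabla w$. Since $X$ is bounded in $\CC^{0.9}$, we must have $[w_j(t_j)]\to\infty$.

Let $t_\star=T_\infty/2$, let $s_j\in(t_\star,t_j]$ maximise $(s-t_\star)^{3/4}[w_j(s)]$, and set $\lambda_j=[w_j(s_j)]^{-2/3}$. Then $\lambda_j\to0$ and $T_j:=(s_j-t_\star)/(2\lambda_j^2)\to\infty$. For any choice of $x_j$, the functions
\[
\tilde w_j(s,y)=w_j(s_j+\lambda_j^2s,x_j+\lambda_jy)
\]
satisfy $[\tilde w_j(0)]=1$ and $[\tilde w_j(s)]\le2$ for $s\in[-T_j,0]$. They solve \eqref{e:DS} with $X(x_j+\lambda_j\cdot)$, $\lambda_j^2Z(x_j+\lambda_j\cdot)$ and $\lambda_j^2\zeta(x_j+\lambda_j\cdot)$ in place of $X$, $Z$ and $\zeta$. After this rescaling, $X$ is still bounded in $\CC^{0.9}$, while $\nabla X\to0$ in $\CC^{-0.1}$ and $Z,\zeta\to0$ in $\CC^{-0.3}$.

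By the Schauder estimates, $\tilde w_j(s)$ is bounded in $\CC^{1.6}$ for $s\in[1-T_j,0]$, and $\tilde w_j$, $\nabla\tilde w_j$ are equicontinuous there. By interpolation, we can choose $x_j$ so that $|\nabla\tilde w_j(0,0)|\ge c>0$. A subsequence then converges to a bounded and non-constant function $w$ on $\R_-\times\R^2$, with bounded gradient, such that
\[
|\partial_sw-\Delta w|\le C|\nabla w|^2\;.
\]
Such functions satisfy an interior H\"older estimate which depends only on $C$ and $\sup|w|$ \cite[Ch.~V, Thm~1.1]{LSU68}. Applying it to $w(\lambda^2s,\lambda y)$ and letting $\lambda\to\infty$ shows that $w$ is constant, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:slow}}

The idea is to build an explicit barrier for the noise mollified at a scale which is polynomial in $N$, and then to transfer it using Lemma~\ref{lem:stab}.

The global norms of $\YY^{n,0}_\delta$ are controlled by the maximum of $O(n^2)$ local ones. By Lemma~\ref{lem:tails} and the Borel--Cantelli lemma, there is thus a deterministic $C$ such that, almost surely, for all small $\eps$ and all $n\in2^{\N}$ with $n\le\eps^{-1/2}$,
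\begin{equation}\label{e:global}
[\YY^{n,0}_{n\eps}]_\infty\le C\log\tfrac1\eps\;,\qquad\tn{\YY^{n,0}_{n\eps}-\YY^{n,0}}_\infty\le\eps^{\kappa/3}\;.
\end{equation}
Multiplying $N$ by a constant does not affect \eqref{e:Osgood}, so we may assume that $N$ is as large as we wish.

Let $M\ge1\vee|g(0)|$ and write $\beta=\beta(4M)$, $N=N(4M)$. We claim that, for some $c_1>0$ independent of $M$ and $t$,
\begin{equation}\label{e:step}
u(t,\cdot)\le M\quad\Longrightarrow\quad u\le4M\ \text{ on }\ \Bigl[t,\,t+\frac{c_1}{\beta^2\log N}\Bigr]\cap[0,T_\infty)\;.
\end{equation}
By \eqref{e:Osgood}, the sum of these time steps over $M=4^j$ diverges. The theorem thus follows from \eqref{e:step} and Proposition~\ref{prop:cont}.

If $g$ has a zero in $(M,4M)$, then this zero is a constant solution to \eqref{e:ren}, and \eqref{e:step} follows by comparison. Assume therefore that $g>0$ on $(M,4M)$, and use \eqref{e:chart} with $u^0=2M$ and $x=0$. Since $g\le5M\beta$ on this interval, the range of $\beta v$ contains $(-\frac15,\frac15)$. After multiplying $\Phi$ by a cutoff function equal to $1$ on $[-\frac16,\frac16]$, we have $|\Phi|\le1$ and $\|\Phi\|_{C^2}\lesssim N$.

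Let $P_1\ge4$ and $\tau\in(0,1)$ be constants to be chosen. Pick a dyadic $\eps_1\in(\frac12N^{-P_1},N^{-P_1}]$, set $\ell=\log\frac1{\eps_1}$, and pick $n\in2^{\N}$ such that $\frac\tau4<\beta^2\ell/n^2\le\tau$. For large $N$ we have $n\le N^2\le\eps_1^{-1/2}$. Let $(p,c)$ be given by \eqref{e:data} with $\eps=\eps_1$, and let $(X,Z,\zeta)=\XX[p,c]$. By \eqref{e:global},
\[
\|X\|_{0.9}+\|\zeta\|_{0.9}\lesssim\sqrt\tau\;,\qquad|c|+\|Z\|_{-0.3}+\bigl\||\nabla X|^2\bigr\|_{-0.3}\lesssim\tau\;.
\]
Hence $Y=8(1-\Delta)^{-1}|\nabla X|^2$ satisfies $\|Y\|_{3/2}\lesssim\tau$, and $0\le Y\le1$ for small $\tau$. Set
\[
V=X+W\;,\qquad W=\tfrac12\log(1+Y)+2s\;,\qquad s\in[0,\tfrac1{20}]\;.
\]
We have $|\nabla V|^2\le2|\nabla X|^2+2|\nabla W|^2$ and $\Delta W+2|\nabla W|^2=\frac12\Delta Y/(1+Y)$, so that
\[
\CE(V)\ge2+\frac{8|\nabla X|^2-Y}{2(1+Y)}-2|\nabla X|^2-|c|-|\zeta|\ge\frac32-C\sqrt\tau\;.
\]
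Fix $\tau$ so small that $\CE(V)\ge1$ and $|V|\le\frac17$.

Now let $(\bar p,\bar c)$ be given by \eqref{e:data} for some $\eps\le\eps_1$. By \eqref{e:global}, the two drivers are at distance at most $2\eps_1^{\kappa/3}\le2N^{-\kappa P_1/3}$. If $P_1$ is large enough, Lemma~\ref{lem:stab} therefore applies with $R=\infty$, $A=CN$, $\bar\Phi=\Phi$ and $\iota=\frac1{100}$. It yields a periodic strict supersolution $\bar V$ with $|\bar V|<\frac16$. The corresponding $\bar u$ takes values in a compact subset of $(M,4M)$ which does not depend on $\eps$. For small $\eps$ we thus have $u_\eps<\bar u$ at time $t$, and hence up to time $t+1/(20n^2)$. Since $n^2\lesssim\beta^2\log N$, letting $\eps\to0$ gives \eqref{e:step}.\qed

\section{Atypical fluctuations of the noise}\label{sec:noise}

We now look at the noise at scale $1/n$, normalised in such a way that its largest fluctuations on the torus are of order one. Write $L=\log n$. Since $C_\eps=C_{n\eps}+\frac L{2\pi}$, we have
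\[
\XX^{n,x}_\eps:=\XX\Bigl[\frac{\eta_{n\eps}}{\sqrt L},\frac{C_\eps}L\Bigr]\ \longrightarrow\ \XX^{n,x}:=L^{-1/2}\cdot\YY^{n,x}-\Bigl(0,\frac I{4\pi},0\Bigr)
\]
almost surely as $\eps\to0$. It is therefore natural to compare $\XX^{n,x}$ with $\XX[h]:=\XX[h,\frac1{2\pi}]$ for functions $h\in L^2(\R^2)$.

\begin{definition}
Fix $q>1$, $R\ge1$ and $\theta,r>0$. A \emph{cell} is a pair $(n,x)$ with $n\in q^{\N}$, $n>2R+4$, and $x\in\lceil n\rceil^{-1}\mathbf Z^2/\mathbf Z^2$. It is \emph{good} if there is $h\in C_c^\infty(\R^2)$ with
\[
\|h\|\le r\;,\qquad\tn{\XX^{n,x}-\XX[h]}_R<\theta\;,
\]
and \emph{bad} otherwise. This depends only on the restriction of $\xi$ to the ball of radius $(R+2)/n$ around $x$. Two cells are \emph{$\Lambda$-separated} if these balls are disjoint, or if their scales differ by a factor of at least $\Lambda$.
\end{definition}

For a cell $\mathfrak c=(n,x)$ and $h\in L^2(\T^2)$, set
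\[
h^{\mathfrak c}(y)=(n\sqrt L)^{-1}h(x+y/n)\,\mathbf 1_{|y|<R+2}\;,
\]
so that $\|h^{\mathfrak c}\|\le\|h\|/\sqrt L$. Suppose that $\YY^{\mathfrak c}(\xi_0)$ exists and that $[\YY^{\mathfrak c}(\xi_0)]_R\le M$. Then $\YY^{\mathfrak c}(\xi_0+h)$ exists and
\begin{equation}\label{e:shift}
\tn{\XX^{\mathfrak c}(\xi_0+h)-\XX[h^{\mathfrak c}]}_R\le C(M,R)\,L^{-1/2}\bigl(1+\|h^{\mathfrak c}\|\bigr)\;.
\end{equation}
To see this, expand the square in the definition of $Z$. The cross term is controlled because $\nabla K*h^{\mathfrak c}\in H^1\subset B^{0.2}_{10,\infty}$, and because the product maps $\CC^{-0.1}\times B^{0.2}_{10,\infty}$ continuously into $B^{-0.1}_{10,\infty}\subset\CC^{-0.3}$.

The first estimate says that separated cells are bad essentially independently, even if they lie on top of each other.

\begin{lemma}\label{lem:bad}
For every $m\ge1$ and $r_1\in(0,r)$, there exists $\Lambda$ such that the following holds for all large $n$. Any $m$ pairwise $\Lambda$-separated cells with scales at least $n$ are simultaneously bad with probability at most $n^{-mr_1^2/2}$.
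\end{lemma}

\begin{proof}
The map $h\mapsto(K*h,S*h)$ is compact from $L^2(B_{R+2})$ into $(\CC^{0.9}\cap W^{1,20})\times\CC^{0.9}$. Since $L^{10}\subset\CC^{-0.3}$, we can find orthonormal functions $e_1,\ldots,e_J\in C_c^\infty(B_{R+2})$ such that the orthogonal projection $\Pi$ onto their span satisfies
\begin{equation}\label{e:proj}
\tn{\XX[h]-\XX[\Pi h]}_R\le\theta/2\qquad\text{for }h\in L^2(B_{R+2})\text{ with }\|h\|^2\le mr_1^2\;.
\end{equation}
Let $\mathfrak c_i=(n_i,x_i)$ be the cells and set $e_{il}=n_i\,e_l(n_i(\cdot-x_i))$. For fixed $i$, these functions are orthonormal in $L^2(\T^2)$. For $i\ne i'$, separation gives $|\langle e_{il},e_{i'l'}\rangle|\le C/\Lambda$. For large $\Lambda$, their Gram matrix thus has norm less than $r^2/r_1^2$, so that
\begin{equation}\label{e:Gram}
\sum_i\|\Pi h^{\mathfrak c_i}\|^2\le\frac1{\log n}\sum_{i,l}\langle h,e_{il}\rangle^2\le\frac{r^2}{r_1^2}\,\frac{\|h\|^2}{\log n}\;,\qquad h\in L^2(\T^2)\;.
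\end{equation}

By Lemma~\ref{lem:tails}, there is $M=M(m,R)$ such that the event $\mathcal A=\{\max_i[\YY^{\mathfrak c_i}]_R\le M\}$ has probability at least $\frac12$. By Borell's inequality \cite{Bor75}, outside an event of probability $e^{-\lambda^2/2}$ one can write $\xi=\xi_0+h$ with $\xi_0\in\mathcal A$ and $\|h\|\le\lambda$. Take $\lambda^2=mr_1^2\log n$. Then \eqref{e:Gram} shows that $\|\Pi h^{\mathfrak c_i}\|\le r$ for some $i$. By \eqref{e:shift} and \eqref{e:proj}, this cell is good if $n$ is large.
\end{proof}

Taking $m=1$ and $r_1=\frac52$, and summing over the $O(n^2)$ cells of each scale, we obtain the following.

\begin{corollary}\label{cor:worst}
If $r=3$, then almost surely all cells of sufficiently large scale are good.
\end{corollary}

In the opposite direction, any prescribed fluctuation of small enough cost occurs at many places.

\begin{lemma}\label{lem:hot}
Let $\sigma\in(0,1)$ and $h_\star\in C_c^\infty(B_R)$ with $\|h_\star\|^2<4\sigma$. Almost surely, for all large $n\in q^{\N}$, every ball of radius $n^{\sigma-1}$ contains the centre of a cell $(n,x)$ with $\tn{\XX^{n,x}-\XX[h_\star]}_R<\theta$.
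\end{lemma}

\begin{proof}
Given a cell $\mathfrak c$, choose $h$ with $h^{\mathfrak c}=h_\star$ and $\|h\|^2=L\|h_\star\|^2$. For large $M$, the event $\mathcal A=\{[\YY^{\mathfrak c}]_R\le M,\ |\xi(h)|\le2\|h\|\}$ has probability at least $\frac12$. By the Cameron--Martin formula,
\[
\PP(\mathcal A+h)\ge\tfrac12e^{-2\|h\|-\|h\|^2/2}=n^{-\|h_\star\|^2/2-o(1)}\;.
\]
By \eqref{e:shift}, the cell has the required property on $\mathcal A+h$ if $n$ is large. A ball of radius $\frac12n^{\sigma-1}$ contains at least $cn^{2\sigma}$ cells that depend on disjoint parts of the noise. The probability that all of them fail is thus at most $\exp(-n^{c'})$ for some $c'>0$. We conclude by summing over the $O(n^2)$ balls centred at grid points, and then over $n$.
\end{proof}

\section{Rapidly growing coefficients}\label{sec:fast}

From now on $f=0$, and we identify $F$ with $g'$. We consider the following two cases.
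\begin{itemize}
\item[(P)] The assumptions of Theorem~\ref{thm:fast} hold.
\item[(L)] One has $g(u)=u(\log u)^a$ for large $u$, with $a>0$.
\end{itemize}
In both cases, we may assume that $g,g',g''>0$ on some half-line $[u_\star,\infty)$. We measure the size of the solution by its \emph{level}
\[
U=\log g(u\vee u_\star)\;,
\]
and we write $F_k$ for the value of $g'$ at the point $u\ge u_\star$ where $\log g(u)=k$. Then $\frac d{dk}\log F_k=DF/F^2$. In case (P), this is bounded above and below by positive constants for large $k$, and $D^2F/F^3$ is bounded. In case (L), as $k\to\infty$,
\begin{equation}\label{e:L}
\frac d{dk}\log F_k\sim a\,F_k^{-1/a}\;,\qquad\frac{D^2F}{F^3}\to0\;.
\end{equation}
Given a cell $(n,x)$, a time $t$ and a level $k$, we set
\[
\hat U(s,y)=U(t+s/n^2,x+y/n)-k\;,\qquad b=F_k\sqrt{\log n}/n\;.
\]
We use \eqref{e:chart} with $\beta=F_k$ and with $u^0$ the point of level $k$. Then $\Phi(0)=1$, the driver associated to \eqref{e:data} is $b\cdot\XX^{n,x}_\eps$, and a value $V$ corresponds to the level $k+\int_0^V\Phi$.

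\subsection{Comparison with a linear equation}

In case (L), $\Phi$ is almost constant, so that the equation is almost linearised by the Hopf--Cole transformation. For $b\in[0,3]$ and $h\in C_c^\infty(\R^2)$ with $\|h\|\le3$, set
\[
P_s=\exp\Bigl(s\bigl(\Delta+bh-\tfrac{b^2}{2\pi}\bigr)\Bigr)\;.
\]
Let $\mathsf B$ be a Brownian motion with generator $\Delta$.

\begin{lemma}\label{lem:FK}
There is a universal $C_0$ such that, for bounded measurable $\phi$, $s\ge0$ and $y,w\in\R^2$,
\begin{align}
|P_s\phi(y)|&\le C_0e^{C_0s}\bigl(\E\,\phi(y+\mathsf B_s)^2\bigr)^{1/2}\;,\label{e:FK1}\\
\log P_se^\phi(y)&\ge\E\,\phi(y+\mathsf B_s+sw)-\tfrac14s|w|^2-C_0(1+s)\;,\label{e:FK2}\\
\|P_s\|_{L^2\to L^2}&\le\exp\Bigl(\tfrac14sb^2\chi\bigl(\|h\|^2-\tfrac4{a_\star}\bigr)\Bigr)\;.\label{e:FK3}
\end{align}
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, $\E\int_0^s|h|(y+\mathsf B_{s'}+s'w)\,ds'\lesssim\|h\|\sqrt s$, uniformly in $y$ and $w$. The first bound thus follows from the Feynman--Kac formula, Cauchy--Schwarz and Khasminskii's lemma \cite{Sim82}. The second follows from the Feynman--Kac formula, Girsanov's theorem and Jensen's inequality. Finally, for $\|\phi\|=1$, \eqref{e:GN} gives
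\[
\langle\phi,(\Delta+bh)\phi\rangle\le-\|\nabla\phi\|^2+b\|h\|\sqrt\chi\,\|\nabla\phi\|\le\tfrac14b^2\chi\|h\|^2\;,
\]
which implies \eqref{e:FK3}.
\end{proof}

\begin{proposition}\label{prop:linear}
Assume (L). There is a universal $C_1$ such that, for all $R,T,A\ge1$, there exist $\theta>0$ and $k_0$ with the following property. Let $(n,x)$ be a cell with $\tn{\XX^{n,x}-\XX[h]}_R<\theta$ for some $h$ as above, and let $k\ge k_0$ be such that $b\le3$. Let $\phi$ be smooth and constant outside a ball, with $\|\phi\|_{C^2}\le A$, and set $\Psi(s,\cdot)=\log P_se^\phi$. Let $T'\le T$ satisfy $t+T'/n^2<T_\infty$.

If $\hat U\le\Psi-C_1$ on the parabolic boundary of $[0,T']\times B_R$, then $\hat U\le\Psi+C_1$ in this cylinder. If $\hat U\ge\Psi+C_1$ on the parabolic boundary, then $\hat U\ge\Psi-C_1$ in the cylinder.
\end{proposition}

\begin{proof}
Let $(X,Z,\zeta)=b\cdot\XX[h]$. This driver is bounded by a universal constant, and we choose $C_1$ so that $|X|\le C_1-2$. The function $V=\log P_se^{\phi+X}$ satisfies $|V-\Psi|\le C_1-2$. It solves \eqref{e:V} with $\Phi=I$, $p=bh$ and $c=b^2/(2\pi)$. By \eqref{e:FK1} and \eqref{e:FK2}, we have $|V|\le J$ on $[0,T]\times\R^2$ for some $J=J(A,T)$. Furthermore, $w=e^{V-X}$ solves
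\[
\partial_sw=\Delta w+2\nabla X\cdot\nabla w+(\tr Z+\zeta)w\;,\qquad w(0)=e^\phi\;.
\]
The Schauder estimates and Gronwall's lemma bound $w$ in $\CC^{3/2}$ in terms of $A$ and $T$, and hence also $V-X$.

The functions $V^\pm=V\pm s/(4T)$ satisfy $\CE(V^\pm)=\pm1/(4T)$. By \eqref{e:data} and \eqref{e:L}, the actual coefficient $\Phi$ at level $k$ tends to $I$ in $C^2([-J-2,J+2])$ as $k\to\infty$. We replace it by a function that agrees with it on $[-J-1,J+1]$ and is globally close to $I$. For small $\theta$, large $k_0$ and all small $\eps$, Lemma~\ref{lem:stab} with $\iota=1/(8T)$ then turns $V^+$ into a strict supersolution, and $V^-$ into a strict subsolution, to the equation driven by $b\cdot\XX_\eps^{n,x}$. These barriers lie within $\frac38$ of $V$. Increasing $k_0$ if necessary, their levels lie within $1$ of $k+V$, and hence within $C_1-1$ of $k+\Psi$. The claim follows by comparing them with $u_\eps$ and letting $\eps\to0$.
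\end{proof}

\subsection{Decay in good cells}

In the remainder of this section we take $q=2$. For large $k$, let $n(k)$ be the largest power of $2$ with $n/\sqrt{\log n}\le F_k$. At this scale, one has $b\in[1,2]$.

\begin{proposition}\label{prop:cool}
Assume either (P), or (L) with $a>a_\star$. There exist positive constants $\delta,R,T,\theta,r,k_0$ and exponents $0<\sigma_0<\sigma<1\wedge\frac{r^2}4$ such that the following holds for all $k\ge k_0$.
\begin{enumerate}
\item One has $F_k^{-\sigma_0}\le\frac d{dk}\log F_k\le\frac1{2\delta}$.
\item If the cell $(n(k),x)$ is good, $t+T/n(k)^2<T_\infty$, and $\hat U\le\delta$ on $[0,T]\times B_R$, then $\hat U(T,y)<0$ for $|y|\le1$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (L), take $\delta=1$ and $\frac1a<\sigma_0<\sigma<\frac{r^2}4<\frac1{a_\star}$. The first claim follows from \eqref{e:L}. Let $h$ be as in the definition of a good cell. By \eqref{e:FK3}, we have $\|P_s\|_{L^2\to L^2}\le e^{-\gamma s}$ for some $\gamma=\gamma(r)>0$. Set
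\[
\phi=1+C_1+2C_0(1+T)\,\omega\;,
\]
where $0\le\omega\le1$ is smooth, vanishes on $B_{R/2}$, and equals $1$ outside $B_R$. For $|y|=R$ we have $\E\,\omega(y+\mathsf B_s)\ge\frac12$. By \eqref{e:FK2}, it follows that $\Psi\ge1+C_1\ge\hat U+C_1$ on the parabolic boundary of $[0,T]\times B_R$.

By \eqref{e:FK1}, $P_1$ is bounded from $L^2$ to $L^\infty$. Splitting $e^\phi$ into its parts inside and outside $B_{R/2}$, we get for $|y|\le1$
\[
e^{\Psi(T,y)}\lesssim Re^{-\gamma T}+e^{CT-R^2/(CT)}\;.
\]
For $R=T^2$ and $T$ large, this gives $\Psi(T,y)+C_1<0$, and we conclude by Proposition~\ref{prop:linear}.

In case (P), there is $\delta_0>0$ such that, uniformly over large $k$, the function $\Phi$ takes values in $[\frac12,2]$ and is bounded in $C^2$ on $[-\delta_0,\delta_0]$. We extend it to $\R$ with a uniformly bounded $C^2$ norm. Take $T=1$, $R=3$ and
\[
V=\delta\bigl(5(1-s)+|y|^2-2\bigr)\;,\qquad13\delta\le\delta_0\;.
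\]
Then $V\ge3\delta$ on the parabolic boundary, and $V(1,y)\le-\delta$ for $|y|\le1$. For $p=0$ and $c=b^2/(2\pi)$, we have
\[
\CE(V)\ge-9\delta-72\delta^2+\tfrac1{4\pi}\ge\tfrac1{20}
\]
in the cylinder, provided that $\delta$ is small. If $\theta$ and $r$ are small, the driver of a good cell is as close as we wish to $\XX[0]$. Lemma~\ref{lem:stab} with $\iota=\delta/2$ then gives a strict supersolution to the actual equation for all small $\eps$. Its level is at least $k+\frac54\delta$ on the parabolic boundary, and at most $k-\frac14\delta$ for $s=1$, $|y|\le1$. This proves the second claim. The first one holds for small $\delta$ and any $\sigma_0>0$, so we can choose $\sigma_0<\sigma<1\wedge\frac{r^2}4$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fast} and of Theorem~\ref{thm:log}(3)}

Fix the constants of Proposition~\ref{prop:cool}. Choose $r_1$ with $4\sigma<r_1^2<r^2$, and then $m$ with $m(r_1^2/2-2\sigma)\ge3$. Let $\Lambda$ be a power of $2$ as in Lemma~\ref{lem:bad}.

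Denote by $E_n$ the event that there are $m$ pairwise $\Lambda$-separated bad cells with scales in $[n,\Lambda^mn]$, whose centres lie within distance $7mn^{\sigma-1}$ of each other. There are $O(n^{2+2\sigma m})$ possible families, so that $\PP(E_n)\lesssim n^{-1}$. Almost surely, $E_n$ therefore fails for all large dyadic $n$. We show that a large value of $u$ forces one of these events.

From now on, levels are taken in $\delta\N$. By the first part of Proposition~\ref{prop:cool}, $n(k)$ takes every large dyadic value $n$, and it does so for at most $O(n^{\sigma_0})$ levels. Fix $t_0\in(0,T_\infty)$. Choose $k_-\ge k_0$ so large that $U<k_-$ up to time $t_0$ and that, with $n=n(k_-)$, one has $T/n^2<t_0$ and $E_n$ fails. Let $k_+$ be a level with $n(k_+)=\Lambda^mn$. We claim that, if $k_-$ is large enough,
\begin{equation}\label{e:claim}
U<k_+\qquad\text{on }[0,T_\infty)\times\T^2\;.
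\end{equation}
Together with the corresponding bound on $-u$ and Proposition~\ref{prop:cont}, this proves both statements.

Suppose that $U(t_1,x_1)\ge k_+$. Starting from $(t_1,x_1,k_+)$, we build a path of triples $(t,x,k)$ with $U(t,x)\ge k$, which we stop when $k=k_-$. Note that all of them have $t>t_0$. Given $(t,x,k)$, let $\hat x$ be a nearest grid point to $x$ at scale $n(k)$.
\begin{itemize}
\item If $(n(k),\hat x)$ is good, we apply Proposition~\ref{prop:cool} to the cylinder ending at time $t$. It provides $t'\le t$ and $x'$ with $|x'-x|\le(R+1)/n(k)$ and $U(t',x')\ge k+\delta$. We step \emph{up} to $(t',x',k+\delta)$.
\item If $(n(k),\hat x)$ is bad, we step \emph{down} to $(t',x,k-\delta)$, where $t'$ is the first time at which $U(\cdot,x)$ equals $k-\delta$.
\end{itemize}
The function $U$ is uniformly continuous on $[0,t_1]\times\T^2$, so each down step decreases the time by at least some fixed amount. It is also bounded there, so there cannot be infinitely many consecutive up steps. The path is therefore finite and ends at level $k_-$.

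We keep only the part of the path after its last visit to level $k_+$. This part starts with a down step and stays between the levels $k_-$ and $k_+$. Two consecutive down steps are thus separated by $O(n^{\sigma_0})$ up steps. For large $n$, they occur at distance at most $d=n^{\sigma-1}$ from each other. Let $x_0$ be the location of the first one. There are two possibilities.

If all down steps occur within distance $3md$ of $x_0$, we use the fact that the path steps down from every level in $(k_-,k_+]$. This gives bad cells at each of the $m$ scales $\Lambda n,\ldots,\Lambda^mn$, so that $E_n$ occurs.

Otherwise, for each $j\in\{1,\ldots,m\}$, there is a down step whose distance from $x_0$ lies in $(3jd-d,3jd]$. These $m$ points are at mutual distance at least $2d$. Since $nd\to\infty$, the corresponding bad cells are separated, and $E_n$ occurs again. This contradiction proves \eqref{e:claim}.\qed

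\section{Explosion}\label{sec:explosion}

In this section, we assume (L) with $\frac12<a<a_\star$ and prove Theorem~\ref{thm:log}(2). Since $a_\star>1$, we can fix $\sigma$ and $r_\star$ such that
\[
\frac1{a_\star}<\frac{r_\star^2}4<\sigma<1\wedge\frac1a\;.
\]

\subsection{Growth near a favourable cell}

By the optimality of $\chi$, there is $\psi\in C_c^\infty(\R^2)$ with $\|\psi\|=1$ and $r_\star^2\|\psi\|_{L^4}^4/(4\|\nabla\psi\|^2)>\frac1{2\pi}$. After a dilation, we can assume that $2\|\nabla\psi\|^2=r_\star\|\psi\|_{L^4}^2$. The function $h_\star=r_\star\psi^2/\|\psi\|_{L^4}^2$ then satisfies $\|h_\star\|=r_\star$ and
\[
\langle\psi,(\Delta+h_\star)\psi\rangle=\frac{r_\star^2\|\psi\|_{L^4}^4}{4\|\nabla\psi\|^2}>\frac1{2\pi}\;.
\]
Hence $\Delta+h_\star-\frac1{2\pi}$ has a positive principal Dirichlet eigenvalue $2\gamma$ on some ball $B_{R_0}$ with $R_0\ge2$ that contains the support of $\psi$. Let $\psi_1$ be the positive eigenfunction, extended by zero. Fix $q\in(1,\sqrt2)$ so close to $1$ that
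\begin{equation}\label{e:sub}
\bigl(\Delta+bh_\star-\tfrac{b^2}{2\pi}\bigr)\psi_1\ge\gamma\psi_1\qquad\text{for }b\in[q^{-2},q^2]\;,
\end{equation}
in the sense of distributions. Fix also $A\ge1$ with $A^2>C_0$ and $A^2-A-2\|h_\star\|_{L^\infty}-1\ge\gamma$. Then $e^{-A|y|}$ satisfies \eqref{e:sub} outside $B_1$. For small $c>0$, the function $\psi_1\vee ce^{-A|y|}$ thus satisfies \eqref{e:sub} on all of $\R^2$, and it is comparable to $e^{-A|y|}$. We can therefore fix $T\ge1$ so large that, for $h=h_\star$ and $b\in[q^{-2},q^2]$,
\begin{equation}\label{e:T}
P_Te^{-A|\cdot|}\ge e^{2C_1+3}e^{-A|\cdot|}\;,\qquad A^2T\ge M_0:=2A\sqrt T+C_0(1+T)+2C_1+3\;.
\end{equation}
Given $R$ and $\theta$, we call a cell $(n,x_\star)$ \emph{favourable} if $\tn{\XX^{n,x_\star}-\XX[h_\star]}_R<\theta$. The next lemma shows that a cone with its tip at such a cell rises at a steady rate.

\begin{lemma}\label{lem:heat}
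There exist $R\ge R_0$, $\theta$ and $k_0$ such that the following holds for large $n\in q^{\N}$. Assume that all cells of scale $n$ are good with $r=3$, and that $(n,x_\star)$ is favourable. Let $H\ge k_0$ be such that $F_H\sqrt{\log n}/n\in[q^{-2},q^2]$, and set
\[
\Gamma=H-An\dist(\cdot,x_\star)\;.
\]
Assume that $t+T/n^2<T_\infty$ and that $U\ge k_0+A+2$ on $[t,t+T/n^2]\times\T^2$. Then $U(t,\cdot)\ge\Gamma$ implies $U(t+T/n^2,\cdot)\ge\Gamma+1$.
\end{lemma}

\begin{proof}
Let $T'\le T$ be maximal such that $U(t+s/n^2,\cdot)\ge\Gamma-M_0$ for all $s\le T'$. Consider a cell $(n,x)$ with $k:=\Gamma(x)\ge k_0$. Since $k\le H$, we have $b\le2$. The function $\hat\Gamma(y)=\Gamma(x+y/n)-k$ is $A$-Lipschitz and vanishes at the origin. For large $R$, we can therefore find a smooth $\phi$, with $C^2$ norm bounded in terms of $A$ and $R$, such that
\[
-R^{3/2}\le\phi\le\hat\Gamma-C_1\ \text{ on }B_R\;,\qquad\phi\ge\hat\Gamma-C_1-1\ \text{ on }B_{R/4}\;,
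\]
and $\phi=-R^{3/2}$ outside $B_{R/2}$. Let $\Psi=\log P_se^\phi$, where $P_s$ is built from the function $h$ approximating the driver of the cell. For $|y|=R$ and $s\le T$, \eqref{e:FK1} gives
\[
e^{\Psi(s,y)}\le C(T)\bigl(e^{-R^{3/2}}+e^{AR-R^2/(CT)}\bigr)\le e^{-AR-M_0-C_1}\;,
\]
if $R$ is large. Hence $\hat U\ge\Psi+C_1$ on the parabolic boundary of $[0,T']\times B_R$. Once $R$ is fixed, we take $\theta$ and $k_0$ from Proposition~\ref{prop:linear}, and obtain
\begin{equation}\label{e:low}
\hat U\ge\Psi-C_1\qquad\text{on }[0,T']\times B_R\;.
\end{equation}

Let $|y|\le1$, $|w|\le2A$ and $s\le T$. By the Gaussian tails of $\mathsf B_s$ and the bound $\E|\mathsf B_s|\le2\sqrt T$, we have for large $R$
\[
\E\,\phi(y+\mathsf B_s+sw)\ge\hat\Gamma(y+sw)-2A\sqrt T-C_1-2\;.
\]
Combining this with \eqref{e:FK2} and \eqref{e:low} yields
\begin{equation}\label{e:low2}
\hat U(s,y)\ge\hat\Gamma(y+sw)-\tfrac14s|w|^2-M_0+1\;,\qquad s\le T'\;.
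\end{equation}
Taking $w=0$ shows that $U\ge\Gamma-M_0+1$ up to time $t+T'/n^2$ at every point within distance $1/n$ of such a cell. At every other point, one has $\Gamma<k_0+A$, so that $U\ge\Gamma+2$ by assumption. By continuity, it follows that $T'=T$.

It remains to gain one level at time $T$ at the points $x+y/n$ with $|y|\le1$ and $(n,x)$ as above. If such a point is at distance at least $2AT/n$ from $x_\star$, we take $w$ of length $2A$ pointing along a shortest geodesic to $x_\star$. Then $\hat\Gamma(y+Tw)=\hat\Gamma(y)+2A^2T$, and \eqref{e:low2} and \eqref{e:T} give $\hat U(T,y)\ge\hat\Gamma(y)+1$.

For the points within distance $2AT/n$ of $x_\star$, we use \eqref{e:low} with $x=x_\star$, $k=H$ and $h=h_\star$. In this case $\hat\Gamma=-A|\cdot|$ on $B_R$, so that
\[
e^\phi\ge e^{-C_1-1}\bigl(e^{-A|\cdot|}-\mathbf 1_{|\cdot|>R/4}\bigr)\;.
\]
By \eqref{e:T} and \eqref{e:FK1}, it follows that $\Psi(T,y)\ge-A|y|+C_1+1$ for $|y|\le2AT$, provided that $R$ is large. Hence $\hat U(T,y)\ge\hat\Gamma(y)+1$ there as well.
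\end{proof}

\subsection{Proof of Theorem~\ref{thm:log}(2)}

Fix $R$, $\theta$ and $k_0$ as in Lemma~\ref{lem:heat}. By Corollary~\ref{cor:worst} and Lemma~\ref{lem:hot}, almost surely, for all large $n\in q^{\N}$, all cells of scale $n$ are good and every ball of radius $n^{\sigma-1}$ contains a favourable one.

The solution started from the constant of level $k_0+A+3$ exists and stays above level $k_0+A+2$ up to some time $t_0>0$, which we can take as small as we like. By comparison, any solution with larger initial condition stays above that level on $[0,t_0]\cap[0,T_\infty)$. We show that $T_\infty\le t_0$ if $\inf u_0$ is large enough. Assume by contradiction that $T_\infty>t_0$.

Define $H_n$ by $F_{H_n}=n/\sqrt{\log n}$. Since $\sigma<\frac1a$, it follows from \eqref{e:L} that, for large $n$,
\[
H_{qn}-H_n+An^\sigma\lesssim n^{1/a}\;,\qquad\frac{F_H\sqrt{\log n}}n\in[q^{-2},q^2]\quad\text{for }H\in[H_n-An^\sigma,H_{qn}]\;.
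\]
Suppose that, at some time $t$ and for some $x\in\T^2$,
\begin{equation}\label{e:cone}
U(t,\cdot)\ge H_n-An\dist(\cdot,x)\;.
\end{equation}
Choose a favourable cell $(n,x_\star)$ with $\dist(x,x_\star)\le n^{\sigma-1}$. By the triangle inequality,
\[
U(t,\cdot)\ge H_n-An^\sigma-An\dist(\cdot,x_\star)\;.
\]
After $O(n^{1/a})$ applications of Lemma~\ref{lem:heat}, the tip of this cone has risen above $H_{qn}$. Thus \eqref{e:cone} holds with $n$ replaced by $qn$ at some time $t'\le t+Cn^{1/a-2}$, provided that $t+Cn^{1/a-2}\le t_0$.

Since $a>\frac12$, we can choose $n_0\in q^{\N}$ so large that all of the above applies to $n\ge n_0$ and that
\[
\sum_{j\ge0}C(q^jn_0)^{1/a-2}\le t_0\;.
\]
If $\inf u_0$ is so large that $U(0,\cdot)\ge H_{n_0}\vee(k_0+A+3)$, then \eqref{e:cone} holds for $n=n_0$ and $t=0$. By induction, it holds for every $n=q^jn_0$ at some time $t\le t_0$. The function $U$ is therefore unbounded on $[0,t_0]\times\T^2$, which contradicts $T_\infty>t_0$.\qed

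\appendix
\section{Symbolic index}

\begin{center}
\begin{tabular}{lll}\toprule
Symbol & Meaning & Section\\\midrule
$\chi$, $a_\star$ & Optimal constant in \eqref{e:GN}, and $2\pi\chi$ & 1.1\\
$D$, $F$ & $g\,\partial_u$ and $g'I+gf$ & 1.1\\
$\XX[p,c]$ & Driver of the function $p$ with counterterm $c$ & 2.1\\
$\YY^{n,x}$ & Driver of the noise seen at scale $1/n$ around $x$ & 2.1\\
$\CE$, $\Phi$ & Residual and coefficient of the rescaled equation & 2.2\\
$\XX^{n,x}$, $\XX[h]$ & Normalised driver and its $L^2$ approximations & 4\\
$U$, $F_k$ & Level of the solution, and value of $g'$ at level $k$ & 5\\
$P_s$ & Semigroup of $\Delta+bh-b^2/(2\pi)$ & 5.1\\\bottomrule
\end{tabular}
\end{center}

\end{document}
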